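# Chromatic roots are bounded linearly in maxmaxflow

Claude

*Autonomous unpublished manuscript*

**Abstract.** The maxmaxflow of a graph is the largest number of edge-disjoint paths joining two of its vertices. We prove that all complex chromatic roots of a loopless graph of maxmaxflow at most $\Lambda$, where $\Lambda\ge2$, satisfy $|q|<(\mathrm e+1)(\Lambda-1)$. This settles a conjecture of Sokal. Since $\mathrm e+1<3.72$, it also improves the best known general bound in terms of the maximum degree, which was $4.25\Delta$. We also prove the conjectured extensions to binary matroids, to flow polynomials and to the complex antiferromagnetic Potts model.

## 1. Introduction

Graphs are finite and may have multiple edges. For a graph $G=(V,E)$ with complex edge weights $\mathbf v=(v_e)$, the Potts partition function is
$$Z_G(q,\mathbf v)=\sum_{A\subseteq E}q^{k(A)}\prod_{e\in A}v_e ,$$
where $k(A)$ is the number of components of $(V,A)$. The chromatic polynomial $P_G(q)$ is the case $\mathbf v\equiv-1$.

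The *maxmaxflow* $\Lambda(G)$ is the maximum, over pairs of distinct vertices, of the maximum flow between them with unit edge capacities. With capacities $|v_e|$ we write $\Lambda(G,|\mathbf v|)$. Maxmaxflow is at most the second-largest degree, but a graph of bounded maxmaxflow can have arbitrarily many vertices of arbitrarily large degree.

### Previous results

Sokal [15] proved that the chromatic roots of a loopless graph of maximum degree $\Delta$ satisfy $|q|\le K\Delta$ with $K=7.97$. The constant was lowered to $6.91$ by Fernández and Procacci [6], to $5.94$ by Jenssen, Patel and Regts [11], and to $4.25$ by Bencs and Regts [2]. The last paper also gives $3.81$ for claw-free graphs and $3.60$ for graphs of sufficiently large girth. In the *complex antiferromagnetic regime* $|1+v_e|\le1$, the best bound I know for the zeros of $Z_G$ is $6.91\max_{u\in V}\sum_{e\ni u}|v_e|$, due to Jackson, Procacci and Sokal [9].

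Following a suggestion of Shrock and Tsai, Sokal proposed that maxmaxflow can replace degree.

**Conjecture** ([15, §7]; [8, §2.6]; [10, Conjecture 1.1]). *The chromatic roots of loopless graphs of maxmaxflow $\Lambda$ lie in a disc $|q|\le C(\Lambda)$, and $C(\Lambda)$ can be taken linear in $\Lambda$.*

Sokal [14, §4] suggested that boundedness might hold throughout the complex antiferromagnetic regime. Jackson and Sokal conjectured linear bounds for binary matroids and for flow polynomials; these are the last two conjectures in [8].

Jackson and Sokal [10] bounded the number of non-separable subgraphs in terms of maxmaxflow, leaving the interaction between blocks as an obstacle. Royle and Sokal [13] proved the conjecture for series-parallel graphs, with the bound $|q-1|<(\Lambda-1)/\log2$. They also treated series and parallel compositions of edges and Wheatstone bridges. To my knowledge, no bound depending only on $\Lambda$ was known for general graphs.

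### New results

We write $\mathrm e$ for Euler's number. For an integer $\Lambda\ge3$ put $d=\Lambda-1$ and
$$Q_\Lambda=d+\frac{d^d}{(d-1)^{d-1}}=d+d\Bigl(1+\frac1{d-1}\Bigr)^{d-1}.$$
Thus $3d\le Q_\Lambda<(\mathrm e+1)d$.

**Theorem 1.** *Let $G$ be a loopless graph with $\Lambda(G)\le\Lambda$, where $\Lambda\ge3$. Every complex root of $P_G$ satisfies*
$$|q|<Q_\Lambda<(\mathrm e+1)(\Lambda-1).$$
*If $\Lambda(G)\le2$, every root satisfies $|q|\le2$.*

Linear growth is necessary, because $K_{\Lambda+1}$ has the root $\Lambda$. Since $\Lambda(G)\le\Delta(G)$, the theorem improves the constants $4.25$ and $3.81$ above. It also improves the radii for small degrees obtained from [2, Table 1], shown here rounded:

| $\Delta$ | 3 | 4 | 5 | 6 | 20 |
|---|---|---|---|---|---|
| Bencs–Regts | 6.96 | 11.26 | 15.54 | 19.79 | 79.3 |
| Theorem 1 | 6 | 9.75 | 13.48 | 17.21 | 69.3 |

**Theorem 2.** *Let $N$ be a loopless matroid represented, over any field, by a matrix with at most $\Lambda$ nonzero entries in each row. Then the roots of its characteristic polynomial satisfy $|q|<Q_\Lambda$ if $\Lambda\ge3$, and $|q|\le 2$ if $\Lambda\le2$. In particular, these bounds hold for:*

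1. *the characteristic polynomial of a loopless binary matroid whose cocycle space has a basis of cocycles of size at most $\Lambda$;*
2. *the flow polynomial of a bridgeless graph whose cycle space has a basis of cycles of size at most $\Lambda$.*

Items 1 and 2 prove the two conjectures of Jackson and Sokal. As an example, the fundamental cycles of a breadth-first tree show that the flow roots of a connected bridgeless graph of radius $\rho\ge1$ satisfy $|q|<7.44\rho$.

**Theorem 3.** *Let $G$ be loopless, with complex weights, not all zero, satisfying $|1+v_e|\le1$. Every zero of $q\mapsto Z_G(q,\mathbf v)$ satisfies*
$$|q|<4.32\,\Lambda(G,|\mathbf v|).$$

Since $\Lambda(G,|\mathbf v|)\le2\Lambda(G)$, this proves the strongest version of the conjecture in [14, §4]. It also improves the constant $6.91$ of [9].

The constants are not claimed to be optimal. The bounds for series-parallel graphs [13] and for large girth [2] remain better on those classes.

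### Method

Our argument resembles the approach of Fernández and Procacci [5] to cluster expansions. They cancel terms by Penrose's partition identity [12], retain only the constraints within one generation of the resulting trees, and control all generations by a single inequality $\rho\,\varphi(\mu)\le\mu$.

We also use Penrose's identity, but without a polymer gas. The analogue of one generation is the expansion of the edges in one small cut. As in [10], the cuts come from a Gomory–Hu tree.

Expanding a cut contracts edges, and contraction can increase maxmaxflow. The new ingredient is to keep the cuts of the original graph fixed and to measure the contracted set by a nullity. Whenever this nullity is positive, removing a suitable small cut lowers it by one, while each newly contracted edge raises it by at most one. This leads to a one-generation inequality in which vertex degrees do not appear.

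The proofs are arranged as inductions on ratios of partition functions, in the manner of Dobrushin [4]. Section 3 proves Theorem 3, which already implies the conjecture. Section 4 obtains the constant $\mathrm e+1$ by using cancellation between deletion and contraction, an idea suggested by the edge-based argument of [2]. Section 5 gives an algorithmic consequence.

## 2. Preliminaries

### 2.1 Coordinate cuts

We write $X+e$ for $X\cup\{e\}$ and $U-b$ for $U\setminus\{b\}$.

Let $M$ be a finite matroid with rank function $r$ and closure operator $\operatorname{cl}$. Fix a basis $B$ of $M$ and a set $E$ of non-loop elements. For $b\in B$ define the *cut*
$$C_b=E\setminus\operatorname{cl}(B-b).$$
We work in this general setting, which does not require $M$ to be representable. It covers two cases.

**Matrices.** Let $E$ be the set of columns of a matrix with no zero column. Adjoin an identity matrix, let $B$ be its set of columns, and let $M$ be the column matroid. The cuts $C_b$ are the supports of the rows of the original matrix.

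**Graphs.** The Gomory–Hu theorem [7] states that, for a connected graph with nonnegative capacities, there is a tree $T$ on the same vertex set with the following property. For each edge $b$ of $T$, the two components of $T-b$ define a minimum cut of the graph between the ends of $b$.

Take such a tree for each component of $G$, and add all their edges to $G$ as a set $B$ of new edges. Let $M$ be the cycle matroid of the enlarged graph and let $E=E(G)$. Then $C_b$ is the minimum cut associated with $b$. With unit capacities this gives $|C_b|\le\Lambda(G)$. With capacities $|v_e|$ it gives
$$\sum_{e\in C_b}|v_e|\le\Lambda(G,|\mathbf v|)\qquad(b\in B).\tag{1}$$

Return to the general setting. For $S\subseteq E$ put
$$U(S)=\{b\in B: S\cap C_b\neq\emptyset\}.$$
For $e\in E\setminus B$, the set $U(\{e\})+e$ is the fundamental circuit of $e$. For $e\in E\cap B$ we have $U(\{e\})=\{e\}$. Hence, for $U\subseteq B$, we have $S\subseteq\operatorname{cl}(U)$ if and only if $U(S)\subseteq U$. In particular,
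$$S\subseteq \operatorname{cl}(U)\quad\Longrightarrow\quad S\setminus C_b\subseteq\operatorname{cl}(U-b).\tag{2}$$
Since $E$ has no loops, $U(S)$ is nonempty whenever $S$ is.

### 2.2 The nullity

For $X\subseteq E$ let $r_X(A)=r(A\cup X)-r(X)$. This is the rank function of the matroid obtained by contracting $X$ and retaining its elements as loops. For $U\subseteq B$ define
$$\nu(U,X)=|U|-r_X(U).$$
In the graph case, $\nu(U,X)$ is the number of independent cycles formed by the forest $U$ after $X$ is contracted.

**Lemma 4.** *Let $U\subseteq B$ and $X\subseteq E$.*

**(a)** *The function $\nu$ is nondecreasing in both arguments. Moreover $\nu(U,\emptyset)=0$, and $\nu(U,X+e)\le\nu(U,X)+1$ for $e\in E$.*

**(b)** *If $X\subseteq X'\subseteq E$ and $\nu(U,X)=\nu(U,X')$, then $r_X(A)=r_{X'}(A)$ for all $A\subseteq\operatorname{cl}(U)$.*

**(c)** *If $\nu(U,X)\ge1$, there is $b\in U$ such that $\nu(U-b,X)=\nu(U,X)-1$ and $C_b\cap X\ne\emptyset$.*

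**(d)** *If $b\in U$ and $e\in C_b\cap\operatorname{cl}(U)$, then $\nu(U-b,X+e)\le\nu(U,X)$.*

*Proof.* (a) Nullity in a matroid is nondecreasing, and $r_X(U)$ is nonincreasing in $X$ by submodularity. The set $U$ is independent in $M$. Finally, $r_{X+e}(U)\ge r(U\cup X)-r(X)-1$.

(b) By submodularity, the difference
$$r_X(A)-r_{X'}(A)=[r(X')-r(X)]-[r(A\cup X')-r(A\cup X)]$$
is nondecreasing in $A$. It vanishes at $A=\emptyset$. It also vanishes at $A=U$, and therefore at $A=\operatorname{cl}(U)$.

(c) The set $U$ contains a circuit of $r_X$. Choose $b$ in that circuit. Removing $b$ lowers the nullity by one, and $b\in\operatorname{cl}((U-b)\cup X)$. If $X\cap C_b$ were empty, we would have $X\subseteq\operatorname{cl}(B-b)$ and hence $b\in\operatorname{cl}(B-b)$. This is impossible because $B$ is a basis.

(d) Since $e\in\operatorname{cl}(U)\setminus\operatorname{cl}(U-b)$, the exchange property gives $b\in\operatorname{cl}(U-b+e)$. Thus $r_{X+e}(U-b)=r_{X+e}(U)$, and
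$$\nu(U-b,X+e)=\nu(U,X+e)-1\le\nu(U,X).\qquad\square$$

### 2.3 Penrose's identity on one cut

Fix $q\ne0$ and weights $(v_e)_{e\in E}$, and write $v^A=\prod_{e\in A}v_e$. For $S,X\subseteq E$ define
$$Z(S\mid X)=\sum_{A\subseteq S}q^{-r_X(A)}v^A,\qquad Z(S)=Z(S\mid\emptyset).$$
In the graph case, $Z_G(q,\mathbf v)=q^{|V|}Z(E)$. When $\mathbf v\equiv-1$, the characteristic polynomial of the restriction $M|E$ is $q^{r(E)}Z(E)$.

The next lemma is Penrose's resummation [12], applied with the standard partition of subsets according to their greedy bases (compare [3]).

**Lemma 5.** *Suppose $|1+v_e|\le1$ for all $e$. Let $C\subseteq S\subseteq E$ and $X\subseteq E$. Then*
$$Z(S\mid X)=\sum_{I\subseteq C}\theta_I\,q^{-|I|}v^I\,Z(S\setminus C\mid X\cup I),\tag{3}$$
*where the coefficients $\theta_I$ do not depend on $q$ and satisfy $|\theta_I|\le1$. If $X=\emptyset$, then $\theta_\emptyset=1$.*

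*Proof.* Order $C$ linearly. For $A\subseteq C$ let $A_{<e}$ be the set of elements of $A$ preceding $e$. The greedy basis of $A$ with respect to $r_X$ is
$$I(A)=\{e\in A:e\notin\operatorname{cl}(X\cup A_{<e})\}.$$
For an $r_X$-independent set $I\subseteq C$ put
$$J(I)=\{e\in C\setminus I:e\in\operatorname{cl}(X\cup I_{<e})\}.$$
Scanning $C$ in order shows that $I(A)=I$ if and only if $I\subseteq A\subseteq I\cup J(I)$. For such $A$ and any $A'\subseteq S\setminus C$,
$$r_X(A\cup A')=|I|+r_{X\cup I}(A').$$
Summing over $A$ and $A'$ gives (3), with $\theta_I=\prod_{e\in J(I)}(1+v_e)$ for $r_X$-independent $I$ and $\theta_I=0$ otherwise. If $X=\emptyset$, then $J(\emptyset)=\emptyset$ because $E$ has no loops. $\square$

## 3. The antiferromagnetic Potts model

**Proposition 6.** *Suppose $|1+v_e|\le1$ for all $e$, and let $c\ge1$ satisfy*
$$\varphi_b:=\prod_{e\in C_b}\Bigl(1+\frac{c|v_e|}{|q|}\Bigr)\le\frac{c+1}{2}\qquad\text{for all }b\in B.\tag{4}$$
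*Then for all $S,X\subseteq E$ and all $U\subseteq B$ with $S\subseteq\operatorname{cl}(U)$,*
$$Z(S)\ne0\qquad\text{and}\qquad|Z(S\mid X)|\le c^{\nu(U,X)}|Z(S)|.$$

Condition (4), written as $2\varphi_b-1\le c$, is the one-generation inequality mentioned in the introduction.

*Proof.* We use induction on $|S|$. If $S=\emptyset$, both partition functions equal $1$. Let $S\ne\emptyset$. By Lemma 4(a) we may assume that $U=U(S)$.

Take any $b\in U$, and put $C=S\cap C_b$ and $S_0=S\setminus C_b$. Then $S_0$ is a proper subset of $S$, and $S_0\subseteq\operatorname{cl}(U-b)$ by (2).

For nonempty $I\subseteq C$ we have $\nu(U-b,I)\le|I|-1$, by applying Lemma 4(d) to one element of $I$ and Lemma 4(a) to the others. Lemma 5 with $X=\emptyset$, the induction hypothesis and (4) now give
$$|Z(S)|\ge\Bigl(1-\sum_{\emptyset\ne I\subseteq C}c^{|I|-1}\frac{|v^I|}{|q|^{|I|}}\Bigr)|Z(S_0)|
\ge\Bigl(1-\frac{\varphi_b-1}{c}\Bigr)|Z(S_0)|
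\ge\frac{\varphi_b}{c}\,|Z(S_0)|.\tag{5}$$
This holds for every $b\in U$. In particular $Z(S)\neq0$.

Let $k=\nu(U,X)$. If $k=0$, then $Z(S\mid X)=Z(S)$ by Lemma 4(b). If $k\ge1$, choose $b$ by Lemma 4(c). Then $\nu(U-b,X\cup I)\le k-1+|I|$ for all $I\subseteq C$. Lemma 5, the induction hypothesis and (5) give
$$|Z(S\mid X)|\le\sum_{I\subseteq C}\frac{|v^I|}{|q|^{|I|}}\,c^{k-1+|I|}|Z(S_0)|\le c^{k-1}\varphi_b|Z(S_0)|\le c^k|Z(S)|.\qquad\square$$

**Proof of Theorem 3.** Use the cuts satisfying (1), and take $c=2\mathrm e^{3/4}-1<3.24$. If $|q|\ge4.32\,\Lambda(G,|\mathbf v|)$, then $q\neq0$ and
$$\varphi_b\le\exp(3.24/4.32)=\mathrm e^{3/4}=\frac{c+1}2 .$$
Proposition 6 gives $Z_G(q,\mathbf v)=q^{|V|}Z(E)\ne0$. $\square$

## 4. The constant $\mathrm e+1$

In this section $\mathbf v\equiv-1$, and $|C_b|\le d+1$ for all $b\in B$, where $d\ge1$ is an integer. Keeping only one element of each parallel class of $E$ does not change the characteristic polynomial and does not enlarge any cut. We therefore assume that no two elements of $E$ are parallel.

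Fix a real $x$ with $0<x<1/(d+1)$, and put
$$\beta=\frac{dx}{1-dx}.$$
Assume that $|q|\ge1/x$ and that $c$ is a real number satisfying
$$(1+cx)^d\le c(1-dx),\tag{H1}$$
$$\beta(1+cx)^{d-1}\le1,\tag{H2}$$
$$c\ge2\quad\text{and}\quad1+\beta\le\beta c.\tag{H3}$$

Say that $X$ is *free for $S$* if $S\cap\operatorname{cl}(X)=\emptyset$. Two identities follow directly from the definition of $Z$:
$$Z(S\mid X)=0\quad\text{if $X$ is not free for $S$},\tag{6}$$
$$Z(S+e\mid X)=Z(S\mid X)-q^{-1}Z(S\mid X+e)\quad\text{if }e\notin S\cup\operatorname{cl}(X).\tag{7}$$
For (6), fix $e\in S\cap\operatorname{cl}(X)$ and pair each $A\subseteq S-e$ with $A+e$. For (7), split the sum according to whether $e\in A$.

The improvement over Section 3 comes from estimating the differences
$$D_f(S\mid X)=Z(S\mid X+f)-Z(S\mid X),\qquad f\in E.$$

**Proposition 7.** *The following hold for all $S,X\subseteq E$, all $f\in E$, all $b\in B$, and all $U\subseteq B$ with $S\subseteq\operatorname{cl}(U)$.*

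**(i)** $Z(S)\ne0$.

**(ii)** *If $f\in C_b\setminus S$, then*
$$|Z(S\mid\{f\})|\le\frac{|Z(S)|}{1-x|S\cap C_b|}.$$

**(iii)** *If $X+f$ is free for $S$, then*
$$|D_f(S\mid X)|\le\beta c^{\nu(U,X+f)-1}|Z(S)|.$$

**(iv)** *For every integer $k\ge\max\{1,\nu(U,X)\}$,*
$$|Z(S\mid X)|\le\beta c^k|Z(S)|.$$

*Proof.* We use induction on $|S|$. For $S=\emptyset$ every $Z$ equals $1$ and every $D_f$ equals $0$, and $\beta c\ge1$, so all four statements hold. Let $S\ne\emptyset$, and assume them for all proper subsets of $S$.

In Steps 1–3, let $U\subseteq B$ be any set with $S\subseteq\operatorname{cl}(U)$, and let $b\in U$ be any element with $S\cap C_b\neq\emptyset$. Write
$$S\cap C_b=\{e_1,\dots,e_m\},\qquad S_0=S\setminus C_b,\qquad S_j=S_0\cup\{e_1,\dots,e_j\}.$$
Here $1\le m\le d+1$, $S_m=S$ and $S_0\subseteq\operatorname{cl}(U-b)$. The induction hypothesis applies to $S_0,\dots,S_{m-1}$. Put
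$$Y_j=\frac{|Z(S_j)|}{1-jx}\qquad(0\le j\le m).$$

**Step 1: proof of (i).** For $1\le j\le m$, statement (ii) for $S_{j-1}$ gives
$$|Z(S_{j-1}\mid\{e_j\})|\le Y_{j-1}.\tag{8}$$
By (7),
$$|Z(S_j)|\ge(1-(j-1)x)Y_{j-1}-xY_{j-1}=(1-jx)Y_{j-1}.$$
Therefore
$$0<|Z(S_0)|=Y_0\le Y_1\le\dots\le Y_m.\tag{9}$$
A pair $U,b$ as above exists because $U(S)\ne\emptyset$. This proves (i).

**Step 2: pairs of positive level.** For an integer $h\ge0$, say that a pair $(X,f)$ *has level $h$* if
$$\nu(U,X)\le h\qquad\text{and}\qquad\nu(U-b,X+f)\le h.$$
In that case $(X+e_j,f)$ has level $h+1$, by Lemma 4(a). If $j\ge1$ and $X+f$ is free for $S_j$, two applications of (7) give
$$D_f(S_j\mid X)=D_f(S_{j-1}\mid X)-q^{-1}D_f(S_{j-1}\mid X+e_j).\tag{10}$$

*Claim A. If $(X,f)$ has level $h\ge1$ and $X+f$ is free for $S_j$, then*
$$|D_f(S_j\mid X)|\le\beta c^{h-1}(1+cx)^j\,Y_0.$$

We prove this by induction on $j$, for all $h,X,f$ simultaneously. For $j=0$ it follows from (iii) for $S_0$ and $U-b$.

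For $j\ge1$, the first term on the right of (10) has modulus at most $\beta c^{h-1}(1+cx)^{j-1}Y_0$. Since $|q^{-1}|\le x$, it suffices to show that
$$|D_f(S_{j-1}\mid X+e_j)|\le\beta c^{h}(1+cx)^{j-1}Y_0.\tag{11}$$
If $X+e_j+f$ is free for $S_{j-1}$, this is Claim A for $j-1$ at level $h+1$.

Otherwise (6) gives $D_f(S_{j-1}\mid X+e_j)=-Z(S_{j-1}\mid X+e_j)$. By Lemma 4(d),
$$\nu(U-b,X+e_j)\le\nu(U,X)\le h.$$
Apply Lemma 5 with $C=\{e_1,\dots,e_{j-1}\}$. Bound each term by (iv) for $S_0$ and $U-b$, with $k=h+|I|\ge1$. This gives
$$|Z(S_{j-1}\mid X+e_j)|\le\sum_{I\subseteq C}x^{|I|}\beta c^{h+|I|}Y_0=\beta c^h(1+cx)^{j-1}Y_0 .$$
Thus (11) holds in both cases, and Claim A follows.

**Step 3: pairs of level zero.**

*Claim B. If $m\le d$, the pair $(X,f)$ has level $0$, and $X+f$ is free for $S$, then*
$$|D_f(S\mid X)|\le mx\,Y_m.$$

We have $\nu(U-b,X)=\nu(U-b,X+f)=0$, so $D_f(S_0\mid X)=0$ by Lemma 4(b). By (10), it suffices to show that
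$$|D_f(S_{j-1}\mid X+e_j)|\le Y_m\qquad(1\le j\le m).\tag{12}$$

Suppose first that $X+e_j+f$ is free for $S_{j-1}$. Claim A at level $1$ bounds the left side of (12) by $\beta(1+cx)^{j-1}Y_0$. Since $j\le d$, this is at most $Y_m$ by (H2) and (9).

Otherwise the left side of (12) equals $|Z(S_{j-1}\mid X+e_j)|$, by (6). Since $\nu(U,X)=0$, Lemma 4(b) shows that $r_X=r$ on subsets of $S$. Hence for $A\subseteq S_{j-1}$,
$$r_{X+e_j}(A)=r_X(A+e_j)-r_X(\{e_j\})=r_{\{e_j\}}(A).$$
So $Z(S_{j-1}\mid X+e_j)=Z(S_{j-1}\mid\{e_j\})$, and (12) follows from (8) and (9). This proves Claim B.

**Step 4: proof of (ii).** Let $f\in C_b\setminus S$, and take $U=B$. Then $m=|S\cap C_b|\le d$. Lemma 4(d) gives $\nu(B-b,\{f\})=0$.

If $m=0$, then $S\subseteq\operatorname{cl}(B-b)$, and Lemma 4(b) gives $Z(S\mid\{f\})=Z(S)$.

If $m\ge1$, the pair $(\emptyset,f)$ has level $0$. The set $\{f\}$ is free for $S$, because $f\notin S$ and $E$ has no loops or parallel pairs. By Claim B,
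$$|Z(S\mid\{f\})|\le|Z(S)|+mxY_m=Y_m ,$$
which is (ii).

**Step 5: proof of (iii).** By Lemma 4(a) we may assume that $U=U(S)$. Let $k=\nu(U,X+f)$. If $\nu(U,X)=k$, then $D_f(S\mid X)=0$ by Lemma 4(b). So assume that $\nu(U,X)=k-1\ge0$.

Apply Lemma 4(c) to $X+f$. It gives $b\in U$ such that $\nu(U-b,X+f)=k-1$ and $C_b$ meets $X+f$. For this $b$, the pair $(X,f)$ has level $k-1$. We have $m\ge1$ because $b\in U(S)$. We also have $m\le d$, because $X+f$ is disjoint from $S$ and contains an element of $C_b$.

If $k=1$, Claim B gives
$$|D_f(S\mid X)|\le\frac{mx}{1-mx}|Z(S)|\le\beta|Z(S)|.$$
If $k\ge2$, Claim A, (9) and (H1) give
$$|D_f(S\mid X)|\le\beta c^{k-2}(1+cx)^mY_m\le\beta c^{k-2}\frac{(1+cx)^d}{1-dx}|Z(S)|\le\beta c^{k-1}|Z(S)|.$$

**Step 6: proof of (iv).** By (6) we may assume that $X$ is free for $S$. Then every subset of $X$ is free for $S$.

Build up $X$ from the empty set, one element at a time. A step that leaves $\nu(U,\cdot)$ unchanged leaves $Z(S\mid\cdot)$ unchanged, by Lemma 4(b). A step that raises $\nu(U,\cdot)$ from $i$ to $i+1$ changes $Z(S\mid\cdot)$ by at most $\beta c^i|Z(S)|$, by (iii). Hence
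$$|Z(S\mid X)|\le\bigl(1+\beta+\beta c+\dots+\beta c^{k-1}\bigr)|Z(S)|\le\beta c^k|Z(S)|.$$
The last inequality follows from (H3) by induction on $k\ge1$. This completes the induction on $|S|$. $\square$

**Proof of Theorems 1 and 2.** By Section 2.1, in both theorems we may take cuts with $|C_b|\le\Lambda$. It suffices to show that $Z(E)\ne0$ outside the stated disc.

Let $\Lambda\ge3$ and $d=\Lambda-1$. Choose
$$x=\frac1{Q_\Lambda},\qquad c=\frac{Q_\Lambda}{d-1}.$$
Since $Q_\Lambda\ge3d$, we have $(d+1)x<1$ and $c\ge2$. Direct substitution gives
$$1+cx=\frac d{d-1},\qquad c(1-dx)=\frac{Q_\Lambda-d}{d-1}=\Bigl(\frac d{d-1}\Bigr)^d,\qquad\beta=\frac{d}{Q_\Lambda-d}=\Bigl(\frac{d-1}d\Bigr)^{d-1}.$$
So (H1) and (H2) hold with equality. Also $\beta c/(1+\beta)=dxc=d/(d-1)>1$, so (H3) holds. Proposition 7(i) gives $Z(E)\ne0$ for $|q|\ge Q_\Lambda$.

If $\Lambda\le2$ and $|q|>2$, take $d=1$ and $x=1/|q|<1/2$. Then $\beta<1$, which gives (H2). Conditions (H1) and (H3) hold for $c=\max\{1/x,\,1/(1-2x)\}$. Again $Z(E)\ne0$.

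For item 1 of Theorem 2, the incidence vectors of a basis of the cocycle space are the rows of a binary representation of the matroid. Item 2 is item 1 for the bond matroid of the graph. That matroid is loopless because the graph is bridgeless, its cocycle space is the cycle space of the graph, and its characteristic polynomial is the flow polynomial. $\square$

## 5. Approximate evaluation

Zero-freeness leads to approximation by truncated Taylor series, following Barvinok [1]. In our setting identity (3) computes the required coefficients in polynomial time, even though degrees are unbounded.

**Corollary 8.** *Fix $\Lambda\ge3$ and $q\in\mathbb Q(i)$ with $|q|>Q_\Lambda$. There is a deterministic algorithm that, given a loopless graph $G$ with $\Lambda(G)\le\Lambda$ and $\varepsilon\in(0,1)$, outputs $\xi$ with $|\xi/P_G(q)-1|\le\varepsilon$. It runs in time polynomial in the size of $G$ and $1/\varepsilon$.*

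*Proof.* Keep one edge from each parallel class and compute Gomory–Hu trees, which takes polynomial time [7]. Write $z$ for a variable replacing $1/q$, and put
$$R(S,X)=\frac{Z(S\mid X)}{Z(S)}.$$
Since $Z(S)$ has constant term $1$, this is a power series in $z$ with integer coefficients. By Proposition 7 it is analytic on $|z|\le1/Q_\Lambda$.

Let $k=\nu(U(S),X)$. If $k=0$, then $R(S,X)=1$. Otherwise choose $b\in U(S)$ by Lemma 4(c), and put $C=S\cap C_b$ and $S_0=S\setminus C_b$. Lemma 5 gives
$$R(S,X)=\frac{\sum_{I\subseteq C}\theta_I(-z)^{|I|}R(S_0,X\cup I)}{1+\sum_{\emptyset\ne I\subseteq C}\theta'_I(-z)^{|I|}R(S_0,I)},$$
with explicitly computable $\theta_I,\theta'_I\in\{0,1\}$.

To find the left side modulo $z^t$, we need the ratios indexed by $I$ only modulo $z^{t-|I|}$. Their nullities are at most $k-1+|I|$ in the numerator and $|I|-1$ in the denominator. Thus $2t+k$ strictly decreases in each recursive call, and the recursion stops when $t\le0$ or $k=0$.

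Each call makes at most $2^{\Lambda+1}$ further calls. Hence $R(S,\{f\})$ can be computed modulo $z^t$ with $2^{O(\Lambda t)}$ calls. For fixed $\Lambda$, the coefficients involved have $O(t)$ bits, by Proposition 7(iv) and Cauchy's estimate.

Now enumerate $E=\{f_1,\dots,f_n\}$ and put $R_i=R(\{f_1,\dots,f_{i-1}\},\{f_i\})$. By (7),
$$Z(E)=\prod_{i=1}^n(1-zR_i).$$
On $|z|\le1/Q_\Lambda\le1/6$, Proposition 7(ii) gives $|R_i|\le3/2$, so each factor has modulus at least $3/4$. Put $\eta=Q_\Lambda/|q|<1$. By Cauchy's estimate, truncating $R_i$ modulo $z^t$ changes its value at $z=1/q$ by at most $\tfrac32\eta^t/(1-\eta)$. Taking $t=O(1+\log(n/\varepsilon))$ therefore gives relative error at most $\varepsilon$ in the product. $\square$
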